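# Constrained linear control is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the basic synthesis problems for linear time-invariant systems with convex polytopic constraints have no algorithmic solution. For one fixed controllable single-input system of order 18, with symmetric constraints containing the origin in their interior, it is undecidable whether a given rational state can be kept within the constraints. It is also undecidable whether the state can be steered to the origin. With one scalar disturbance, it is undecidable whether a robust control invariant set exists, and whether the constrained $H_\infty$ problem is solvable at a given level. Achievability of a finite $\ell_2$ gain is neither recursively enumerable nor co-recursively enumerable. The same construction shows that termination of a single-path linear-constraint loop from a given state is undecidable over $\mathbb R$, $\mathbb Q$ and $\mathbb Z$. The main tool is a convex transition relation that forces a computation by carrying its own dual variables.

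## 1. Introduction

### 1.1 The problems

Consider
$$
x_{t+1}=Ax_t+Bu_t+Gw_t,\qquad x_t\in X,\quad u_t\in U,\quad w_t\in W. \tag{1}
$$
The matrices are rational, and $X,U,W$ are rational convex polytopes with the origin in their interiors. We write $\|\cdot\|$ for the maximum norm, $|\cdot|$ for the Euclidean norm, and $\mathbf 1$ for the all-ones vector.

A *policy* chooses $u_t$ as an arbitrary function of $w_0,\dots,w_{t-1}$. It is *safe* from $x_0$ if the constraints hold at all times for all disturbance sequences. The states that admit a safe policy form the maximal robust control invariant set $X_\infty$. By Bertsekas [5], $X_\infty$ is the intersection of the decreasing sequence of polytopes
$$
X^{(0)}=X,\qquad X^{(k+1)}=\{x\in X:\ \exists u\in U,\ Ax+Bu+GW\subseteq X^{(k)}\}. \tag{2}
$$

A policy *achieves gain* $\gamma$ if it is safe from $x_0=0$ and
$$
\sum_{t=0}^T\big(|x_t|^2+|u_t|^2\big)\le\gamma^2\sum_{t=0}^T|w_t|^2 \tag{3}
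$$
for all $T$ and all disturbances in $W$. The *constrained $H_\infty$ problem* asks for such a policy. Let $\gamma^*\in[0,\infty]$ be the infimum of the achievable gains.

When $G=0$, we write $\mathcal C$ for $X_\infty$. We write $\mathcal N\subseteq\mathcal C$ for the set of states that can be steered to $0$ in finite time within the constraints.

Without constraints, these questions are answered by rank conditions and Riccati equations. Mayne, Raković, Vinter and Kerrigan [13] sought a constrained counterpart. They obtained piecewise quadratic finite-horizon value functions, as in explicit model predictive control [2], when state constraints are absent or satisfy a nondegeneracy condition. Assuming a suitable invariant terminal set, they obtained a controller with finite gain. They left the general state-constrained case open. We show that its infinite-horizon version has no effective solution.

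### 1.2 Previous results

**Positive results.** Affine policies give tractable sufficient conditions for bounded gain [9], and lower bounds on the optimal cost can be computed [17]. The set $X_\infty$ has convergent outer approximations and, under additional assumptions, inner approximations [16]. Vidal, Schaffert, Lygeros and Sastry [18] proved that controlled invariance is semi-decidable. They proved it decidable for systems in controllable canonical form with a scalar unbounded input, a scalar bounded disturbance, and a rectangular state constraint.

**Hardness with convex constraints.** Villanueva and Houska [19] proved that checking control invariance of a given polytope is coNP-complete. They deduced that computing $\mathcal C$ is coNP-hard. Fijalkow, Ouaknine, Pouly, Sousa-Pinto and Worrell [8] proved that reachability with a convex polytope of inputs is at least as hard as the Positivity Problem for linear recurrences, whose decidability is open.

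**Undecidability.** Earlier undecidability results use a nonconvex ingredient. Examples are input sets that are unions of affine subspaces [8], saturated dynamics [6], and the nonlinear closed loop of a prescribed predictive controller (Löfberg [12]). In (1) the controller is free, and the admissible trajectories form a convex set.

**Loops.** A *single-path linear-constraint loop* is a transition relation given by one conjunction of rational linear inequalities. Deciding its termination has been a central open problem in program analysis [4]. Ben-Amram, Genaim and Masud [3] proved undecidability over $\mathbb Z$ when an irrational coefficient is allowed, and complexity lower bounds for rational coefficients. Karimov, Ouaknine and Worrell [11] recently proved that termination from *all* real states is decidable.

### 1.3 Results

Fix an enumeration of Turing machines. On empty input, machine $j$ accepts, rejects, or runs forever. Let $\Sigma_1$ be the class of recursively enumerable sets and $\Pi_1$ the class of their complements. The accepting indices and the rejecting indices each form a $\Sigma_1$-complete set.

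**Theorem 1 (one plant, no disturbance).** Let $n=18$ and consider the controllable system
$$
x^+=(x_2,\dots,x_n,u),\qquad u\in[-1,1].
$$
There are a rational polytope $X=-X$, with $[-\frac12,\frac12]^n\subseteq X\subseteq[-1,1]^n$, and a computable map $j\mapsto x(j)\in\mathbb Q^n$ such that:

- **(a)** If machine $j$ accepts, then $x(j)\in\mathcal N$.
- **(b)** If it runs forever, then $x(j)\in\mathcal C$, and every infinite admissible trajectory from $x(j)$ has $\|x_t\|=1$ for all $t$.
- **(c)** If it rejects, then $x(j)\notin\mathcal C$.

Membership of a rational point in $\mathcal C$ is $\Pi_1$-complete, and membership in $\mathcal N$ is $\Sigma_1$-complete.

For this plant it is therefore undecidable whether the infinite-horizon constrained linear-quadratic cost at a given state is finite. No computable function of $x\in\mathcal N\cap\mathbb Q^n$ bounds the horizon needed to reach the origin, since such a bound would reduce membership in $\mathcal N$ to a linear program.

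**Theorem 2 (robust invariance and $H_\infty$ control at a given level).** There are a fixed system (1) of order 38, with $A$ nilpotent and $U=W=[-1,1]$, and a computable sequence of symmetric state-constraint polytopes $Y_j$, with $0\in\operatorname{int}Y_j$, such that:

- If machine $j$ rejects, then $X_\infty=\emptyset$.
- Otherwise some policy achieves gain $7$.

Existence of a nonempty robust control invariant set is $\Pi_1$-complete. So is achievability of gain $\gamma$, for each fixed rational $\gamma\ge7$. Finite termination of the recursion (2) is $\Sigma_1$-complete.

**Theorem 3 (finite gain when safety is guaranteed).** There are a fixed system (1) of order 55, with $A$ nilpotent and $U=W=[-1,1]$, and a computable sequence of state-constraint polytopes $Y'_j$, with $0\in\operatorname{int}Y_j'$, such that:

- The constant input $u\equiv\frac12$ is safe from $0$ for every $j$.
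- $\gamma^*<\infty$ if and only if machine $j$ accepts.

By Theorems 2 and 3, neither the systems with $\gamma^*<\infty$ nor those with $\gamma^*=\infty$ can be enumerated. Hence no family of finite, effectively checkable certificates is complete for either property. This applies to matrix inequalities, to sum-of-squares storage functions, and to predictive controllers with verified terminal conditions.

**Theorem 4 (loops).** For each of $\mathbb R$, $\mathbb Q$ and $\mathbb Z$, there is a fixed single-path linear-constraint loop for which termination from a given initial state is undecidable. The loop has 8 variables over $\mathbb R$ and $\mathbb Q$, and 9 over $\mathbb Z$.

To the best of my knowledge, none of these problems was previously known to be undecidable, even with the dimension and all the data allowed to vary.

### 1.4 The idea

We simulate a counter machine. Let $b\ge0$ encode a counter, and let $z\in[0,1]$ be the controller's claim that the counter is zero. A linear inequality can force $z=1$ when $b=0$. The difficulty is the nonconvex condition $zb=0$.

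We add a price $p$, chosen by the controller. In a correct computation the product $pb$ obeys a linear recursion in each mode of the machine. We also add a state $g$ that follows this recursion. A false claim, however small, opens a gap between $g$ and $pb$. The gap grows exponentially and eventually violates the bounds on the state.

The prices are modelled on complementary slackness in a discounted linear program. Checking many zero tests through one accumulated quantity is related to the controlling counter of Czerwiński and Orlikowski [7]. We also use two standard devices: "big-M" inequalities, and points on a parabola to obtain convex position (compare [15]).

## 2. A convex relation that forces a computation

### 2.1 The machine

A two-counter machine has states $q\in\{1,\dots,N\}$ and counters $k\in\mathbb N^2$. Its *mode* is $\mu=(q,a)$, where $a_i=1$ if $k_i=0$ and $a_i=0$ otherwise. The mode determines the next state $q_\mu$ and an increment $\Delta_\mu\in\{-1,0,1\}^2$, with $\Delta_{\mu,i}\ge0$ when $a_i=1$. In two special states, $\mathrm{acc}$ and $\mathrm{rej}$, the configuration never changes.

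By Minsky's theorem [14, Ch. 14], we can fix one such machine and a computable map from $j$ to initial configurations with the following property. The run reaches $\mathrm{acc}$ exactly when Turing machine $j$ accepts, and reaches $\mathrm{rej}$ exactly when it rejects. We take the initial state to differ from $\mathrm{acc}$ and $\mathrm{rej}$.

Let $\tau_i(q,k)\in\mathbb N\cup\{\infty\}$ be the number of steps from $(q,k)$ until counter $i$ is first zero. Then $\tau_i\ge k_i$, and $\tau_i=0$ when $k_i=0$.

**Lemma 5.** There is an integer $c$, depending only on the machine, such that $\tau_i(q,k)$ is either $\infty$ or at most $c(1+k_1+k_2)$. In particular, $\tau_i$ is computable.

*Proof.* Take $i=1$. Implied constants depend only on the machine. Until counter 1 vanishes, the run agrees with a modified run in which the machine is always told that counter 1 is nonzero, and that counter may become negative. In the modified run, $(q,k_2)$ evolves autonomously.

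While $k_2>0$, the next state depends only on $q$. So after at most $N$ such steps the states cycle with period at most $N$, and counter 2 changes by a fixed integer per period. Hence counter 2 vanishes within $O(1+k_2)$ steps or never. For the same reason, consecutive visits to $k_2=0$ are $O(1)$ steps apart. Only $N$ pairs $(q,k_2)$ have $k_2=0$. So within $O(1)$ steps of the first visit, either a pair repeats or the last visit occurs.

In every case, the modes of the modified run become periodic after $O(1+k_2)$ steps, with period $O(1)$. At that point counter 1 is $O(1+k_1+k_2)$, and thereafter it changes by a fixed integer per period. If this integer is negative, the counter vanishes within $O(1+k_1+k_2)$ steps. Otherwise it vanishes by the end of the first period or never. ∎

### 2.2 The relation

Put $\lambda=27N^2+39$. Encode the state $q$ by
$$
v_q=\big(q/N,\ q^2/N^2,\ [q=\mathrm{acc}]\big)\in[0,1]^3,
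$$
where the last coordinate is an indicator. Let $\Theta$ be the convex hull of these points. The affine function
$$
\ell_q(\theta)=N^2\theta_2-2qN\theta_1+q^2
$$
satisfies $\ell_q(v_r)=(r-q)^2$. Therefore
$$
0\le\ell_q(\theta)\le3N^2\|\theta-v_q\|\qquad(\theta\in\Theta). \tag{4}
$$

Encode the counters by $b_i=1-2^{-k_i}\in\{0\}\cup[\frac12,1)$. In mode $\mu$ they are updated by $b^+=M_\mu b+d_\mu$, where
$$
M_\mu=\operatorname{diag}\big(2^{-\Delta_{\mu,1}},2^{-\Delta_{\mu,2}}\big),\qquad d_\mu=\mathbf 1-M_\mu\mathbf 1.
$$
For $\mu=(q,a)$ and $z\in[0,1]^2$, define the nonnegative affine function
$$
s_\mu(\theta,z)=\ell_q(\theta)+\sum_{i:\,a_i=0}z_i+\sum_{i:\,a_i=1}(1-z_i).
$$
It measures the mismatch between $(\theta,z)$ and the mode $\mu$.

Our variables are
$$
\xi=(\theta,b,p,g)\in\Omega:=\Theta\times[0,1]^2\times[0,1]^2\times[0,2]\subset\mathbb R^8.
$$
Let $R$ be the set of pairs $(\xi,\xi^+)\in\Omega^2$ for which some $z\in[0,1]^2$ satisfies the following inequalities **for every mode $\mu$**, with $s_\mu=s_\mu(\theta,z)$:
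$$
\begin{aligned}
&\text{(R0)}&\ell_{\rm rej}(\theta)&\ge1,\\
&\text{(R1)}&z&\ge\mathbf 1-2b,\\
&\text{(R2)}&\|\theta^+-v_{q_\mu}\|&\le s_\mu,\\
&\text{(R3)}&\|b^+-M_\mu b-d_\mu\|&\le2s_\mu,\\
&\text{(R4)}&M_\mu p^+&\le\lambda p-(\lambda-1)z+2s_\mu\mathbf 1,\\
&\text{(R5)}&g^+&\ge\lambda g+d_\mu\cdot p^+-3s_\mu.
\end{aligned}
$$
This is a finite conjunction of rational linear inequalities in $(\xi,\xi^+,z)$. Its projection $R$ is a rational convex polytope, and it does not depend on $j$.

### 2.3 The true run is feasible

Fix $j$. Let $(q_t,k_t)$ be the run, with modes $\mu_t=(q_t,a_t)$. Define $\xi_t^*=(\theta_t^*,b_t^*,p_t^*,g_t^*)$ by
$$
\theta_t^*=v_{q_t},\qquad b^*_{t,i}=1-2^{-k_{t,i}},\qquad p^*_{t,i}=2^{k_{t,i}}\lambda^{-\tau_i(q_t,k_t)},\qquad g_t^*=p_t^*\cdot b_t^*, \tag{5}
$$
where $\lambda^{-\infty}=0$. Since $\tau_i\ge k_i$, we have $\xi_t^*\in\Omega$. By Lemma 5, the rational vector $\xi_t^*$ is computable from $j$ and $t$.

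**Lemma 6.** If $q_t\ne\mathrm{rej}$, then $(\xi_t^*,\xi_{t+1}^*)\in R$.

*Proof.* Drop stars and time indices, and take $z=a_t$. Conditions (R0) and (R1) are immediate.

First let $\mu=\mu_t$, so that $s_\mu=0$. Conditions (R2) and (R3) hold by construction. For (R4), there are two cases.

- If $k_i>0$, then $z_i=0$, and $\tau_i$ drops by one or remains infinite. Hence $(M_\mu p^+)_i=\lambda p_i$.
- If $k_i=0$, then $p_i=z_i=1$. The right side equals $1$, and the left side is at most $1$ because $\Delta_{\mu,i}\ge0$.

In the second case $b_i=0$. Therefore
$$
g^+=(M_\mu p^+)\cdot b+d_\mu\cdot p^+=\lambda g+d_\mu\cdot p^+,
$$
which gives (R5).

Now let $\mu\ne\mu_t$, so that $s_\mu\ge1$. Condition (R2) holds because $\Theta\subseteq[0,1]^3$. Condition (R3) holds because $M_\mu b+d_\mu\in[-1,1]^2$. The entries of $M_\mu-M_{\mu_t}$ and $d_\mu-d_{\mu_t}$ have absolute value at most $3/2$. So (R4) and (R5) follow from the same inequalities for $\mu_t$. ∎

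### 2.4 Every deviation is amplified

For $\xi\in\mathbb R^8$, put
$$
D_t(\xi)=\|(\theta,b)-(\theta_t^*,b_t^*)\|,\qquad \Psi_t(\xi)=g-p\cdot b_t^*-D_t(\xi).
$$
Note that $\Psi_0(\xi_0^*)=0$.

**Lemma 7.** For all $t$ and all $(\xi,\xi^+)\in R$,
$$
\Psi_{t+1}(\xi^+)\ge\lambda\Psi_t(\xi)+D_t(\xi). \tag{6}
$$

*Proof.* Let $z$ witness $(\xi,\xi^+)\in R$. We use (R2)–(R5) only for $\mu=\mu_t$. Write
$$
M=M_\mu,\quad d=d_\mu,\quad s=s_\mu,\quad D=D_t(\xi),\quad \zeta=z\cdot b_t^*\ge0.
$$

If $a_{t,i}=0$, then $b_{t,i}^*\ge\frac12$, so $z_i\le2z_ib_{t,i}^*$. If $a_{t,i}=1$, then $b_{t,i}^*=0$, and (R1) gives $1-z_i\le2b_i\le2D$. Together with (4), these bounds yield
$$
s\le(3N^2+4)D+2\zeta. \tag{7}
$$
Since $b_{t+1}^*=Mb_t^*+d$, conditions (R2) and (R3) give
$$
D_{t+1}(\xi^+)\le2D+2s. \tag{8}
$$
Taking the inner product of (R4) with $b_t^*\in[0,1]^2$ gives
$$
(Mp^+)\cdot b_t^*\le\lambda\,p\cdot b_t^*-(\lambda-1)\zeta+4s.
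$$
Combining this with (R5), we obtain
$$
\begin{aligned}
g^+-p^+\cdot b_{t+1}^*&=g^+-d\cdot p^+-(Mp^+)\cdot b_t^*\\
&\ge\lambda(g-p\cdot b_t^*)+(\lambda-1)\zeta-7s.
\end{aligned}
$$
Now subtract (8) and apply (7):
$$
\begin{aligned}
\Psi_{t+1}(\xi^+)&\ge\lambda\Psi_t(\xi)+(\lambda-2)D+(\lambda-1)\zeta-9s\\
&\ge\lambda\Psi_t(\xi)+(\lambda-27N^2-38)D+(\lambda-19)\zeta.
\end{aligned}
$$
The choice of $\lambda$ gives (6). ∎

We apply this through the following observation.

**Lemma 8.** Let $(\Phi_t)$ be bounded, with $\Phi_0=0$ and $\Phi_{t+1}\ge\lambda\Phi_t+e_t$, where $e_t\ge0$. Then $e_t=0$ for all $t$.

*Proof.* By induction, $\Phi_T\ge\lambda^{T-t-1}e_t$ for all $T>t$. Let $T\to\infty$. ∎

### 2.5 Proof of Theorem 4

If machine $j$ does not reject, Lemma 6 gives an infinite rational $R$-path from $\xi_0^*$.

Conversely, let $(\xi_t)$ be any infinite real $R$-path from $\xi_0^*$. The sequence $\Psi_t(\xi_t)$ is bounded, so Lemmas 7 and 8 give $D_t(\xi_t)=0$ for all $t$. Thus $\theta_t=v_{q_t}$, and (R0) shows that the machine never rejects.

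So, over $\mathbb R$ or $\mathbb Q$, the loop $R$ terminates from $\xi_0^*$ exactly when machine $j$ rejects.

For the integers, write
$$
R=\{(\xi,\xi^+):\ H(\xi,\xi^+)\le f\},
$$
with an integer matrix $H$ and an integer vector $f$. Put $L=(2\lambda^c)^2$, and consider the loop on $(y,\nu)\in\mathbb Z^8\times\mathbb Z$ given by
$$
\nu^+=L\nu,\qquad H(Ly,y^+)\le\nu^+f.
$$
Start it at
$$
\nu_0=N^2(2\lambda^c)^{1+k_{0,1}+k_{0,2}},\qquad y_0=\nu_0\xi_0^*.
$$
Every infinite path gives an infinite $R$-path $y_t/\nu_t$ from $\xi_0^*$. In the other direction, the sum of the counters grows by at most 2 per step. So (5) and Lemma 5 show that $\nu_0L^t\xi_t^*$ is integral for every $t$. Hence this loop also terminates exactly when machine $j$ rejects. ∎

## 3. Proof of Theorem 1

We now realize $R$ in a controllable single-input system with the origin in the interior of its constraints.

### 3.1 The polytope

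An infinite admissible trajectory of the shift register corresponds to a scalar sequence $\sigma_0,\sigma_1,\dots$ all of whose *windows* $(\sigma_s,\dots,\sigma_{s+17})$ lie in $X$. Call such a sequence *admissible*. The input bound is implied by $X\subseteq[-1,1]^{18}$.

Write a window as
$$
x=(h,y,h',y')\in\mathbb R\times\mathbb R^8\times\mathbb R\times\mathbb R^8.
$$
Choose an integer $K>0$ such that $H(4y,4y')-f\le\frac K2\mathbf 1$ whenever $\|y\|,\|y'\|\le1$.

We need a version of (6) with errors. Hoffman's theorem [10] states that, since $R$ is nonempty, the distance from any $\eta\in\mathbb R^{16}$ to $R$ is at most a fixed constant times $\|(H\eta-f)_+\|$. For all $j$ and $t$, the function $D_t$ is 1-Lipschitz and $\Psi_t$ is 4-Lipschitz. Apply (6) at a nearest point of $R$. We obtain an integer $\Lambda\ge1$, independent of $j$ and $t$, such that for every $\rho\ge0$,
$$
H(\xi,\xi^+)-f\le K\rho\mathbf 1
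\quad\Longrightarrow\quad
\Psi_{t+1}(\xi^+)\ge\lambda\Psi_t(\xi)+D_t(\xi)-\Lambda\rho. \tag{9}
$$

Put $\kappa=1/(2\Lambda)$. Let $P$ be the set of $x\in[-1,1]^{18}$ satisfying
$$
\begin{aligned}
&\text{(P1)}&H(4y,4y')-f&\le K(1-h)\mathbf 1,\\
&\text{(P2)}&1-h'&\le5(1-h)+\kappa y_3.
\end{aligned}
$$
Here $y_3$ is the third coordinate of $y$, which carries the acceptance indicator. Define
$$
X=P\cap(-P),\qquad x(j)=\big(1,\ \xi_0^*/4,\ 1,\ \xi_1^*/4\big)\in[0,1]^{18}.
$$
On the unit cube, (P1) and (P2) hold automatically when $h\le\frac12$. Hence
$$
\|x\|\le1\ \text{ and }\ |x_1|\le\tfrac12\quad\Longrightarrow\quad x\in X. \tag{10}
$$
In particular, $X\supseteq[-\frac12,\frac12]^{18}$. For the same reason, every $x\in[0,1]^{18}$ lies in $-P$.

### 3.2 Constructing trajectories

Consider a concatenation of *frames* $(h_t,\xi_t^*/4)$ of length 9, with $h_t\in[0,1]$. All entries other than the $h_t$ lie in $[0,\frac12]$. By (10), we need only check (P1) and (P2) for windows that begin at an entry $h_t>\frac12$.

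If the machine runs forever, take $h_t\equiv1$. Lemma 6 gives (P1), and (P2) is clear. Thus $x(j)\in\mathcal C$.

If the machine accepts, let $t_0\ge1$ be the first time with $q_{t_0}=\mathrm{acc}$. Take $h_t=1$ for $t\le t_0$. Then set $h_{t+1}=h_t-\kappa/4$ until the first $T$ with $h_T\le\frac12$. After frame $T$, continue with zeros. Lemma 6 again gives (P1). Condition (P2) holds because $y_3=\frac14$ in frames $t_0,\dots,T$.

The resulting sequence is admissible, finitely supported, and takes values in $[0,1]$. This proves (a).

### 3.3 There is no escape without acceptance

Suppose the machine does not accept, and take any admissible sequence beginning with $x(j)$. Cut it into frames $(h_t,y_t)$, and put
$$
\xi_t=4y_t,\qquad \rho_t=1-h_t\ge0,\qquad D_t=D_t(\xi_t).
$$
The third coordinate of $\theta_t^*$ is always zero, so $|y_{t,3}|\le D_t$. Hence (P2) gives
$$
\rho_{t+1}\le5\rho_t+\kappa D_t. \tag{11}
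$$
Let $\Phi_t=\Psi_t(\xi_t)-\Lambda\rho_t$. By (P1), (9) and (11),
$$
\Phi_{t+1}\ge\lambda\Psi_t(\xi_t)-6\Lambda\rho_t+\tfrac12D_t\ge\lambda\Phi_t+\tfrac12D_t.
$$
The sequence $\Phi_t$ is bounded, and $\Phi_0=0$. Lemma 8 gives $D_t=0$ for all $t$. Since $\rho_0=0$, (11) then gives $\rho_t=0$ for all $t$.

Every window therefore contains an entry $h_t=1$. This completes the proof of (b).

Moreover, (P1) now says that $(\xi_t,\xi_{t+1})\in R$, and we have $\theta_t=v_{q_t}$. By (R0), the machine never rejects. This proves (c).

Parts (a)–(c) give both hardness claims. For the upper bounds, $x\notin\mathcal C$ exactly when $x\notin X^{(k)}$ for some $k$. Likewise, $x\in\mathcal N$ exactly when the linear program for reaching $0$ in $k$ steps is feasible for some $k$. Both conditions are recursively enumerable. ∎

## 4. Proof of Theorem 2

In this section and the next, $n=18$, and $X$, $\mathcal C$ and $x(j)$ are those of Theorem 1. Write $X=\{x:Fx\le\mathbf 1\}$. Since $X\supseteq[-\frac12,\frac12]^n$, we have $Fx\le2\cdot\mathbf 1$ on the unit cube.

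**The system.** The state is $(x,\omega)\in\mathbb R^n\times\mathbb R^{n+2}$, with
$$
x^+=(x_2,\dots,x_n,u),\qquad \omega^+=(\omega_2,\dots,\omega_{n+2},w).
$$
Thus $x_i$ is the input applied one step after the disturbance $\omega_{i+1}$. Put
$$
\Gamma(\omega)=\sum_{i=2}^{n+1}(1-\omega_i).
$$
Let $P_j$ be the subset of $[-1,1]^{2n+2}$ on which
$$
Fx\le(1+\Gamma(\omega))\mathbf 1,\qquad \|x-x(j)\|\le2\big(\Gamma(\omega)+1+\omega_1\big). \tag{12}
$$
Set $Y_j=P_j\cap(-P_j)$. All its defining inequalities are strict at the origin.

**The machine rejects.** From any initial state, apply the disturbance $-1,1,1,\dots$. At time $n+2$ we have $\omega=(-1,1,\dots,1)$, so (12) forces $x=x(j)$. From then on $\Gamma=0$, so (12) forces $x\in X$ forever. This contradicts Theorem 1(c). Hence $X_\infty=\emptyset$.

**The machine does not reject.** Let $\sigma$ be an admissible sequence beginning with $x(j)$, and start the system at the origin.

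First consider disturbances with values in $\{-1,0,1\}$. Let $r_t$ be the position of $w_t$ in its run of consecutive equal values, counted from $0$. Set
$$
u_0=0,\qquad u_{t+1}=w_t\,\sigma_{r_t}.
$$
Now $\Gamma$ is always a nonnegative integer. If $\Gamma\ge1$, both parts of (12) hold automatically.

If $\Gamma=0$, then $\omega_2=\dots=\omega_{n+1}=1$. So $x$ is a window of $\sigma$, and the first part of (12) holds. If also $\omega_1=-1$, the run of ones begins at $\omega_2$, and $x=x(j)$. Otherwise $1+\omega_1\ge1$. In both cases the second part holds.

The state therefore stays in $P_j$. The policy is odd in $w$, so the state also stays in $-P_j$.

For a general disturbance in $[-1,1]$, take independent random variables $\tilde w_t$, equal to $\operatorname{sign}w_t$ with probability $|w_t|$ and to $0$ otherwise. Define
$$
u_t(w)=\mathbb E\,u_t(\tilde w).
$$
This is a deterministic function of $w_0,\dots,w_{t-1}$. By linearity, the resulting state is the expectation of the state under $\tilde w$. It lies in $Y_j$ by convexity. Also,
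$$
|u_{t+1}|\le\mathbb E|\tilde w_t|=|w_t|.
$$
Each input appears in $n$ states, and each disturbance in $n+2$ states. Hence (3) holds with $\gamma^2=2n+3=39<49$.

**Upper bounds.** By compactness, $X_\infty=\emptyset$ exactly when some iterate of (2) is empty. So nonemptiness is in $\Pi_1$.

The set of all policies is a product of copies of $U$, and is therefore compact. Safety and (3) are closed conditions, each involving a finite horizon. So gain $\gamma$ is achievable exactly when it is achievable on every finite horizon. Each finite-horizon question is a first-order sentence over the reals, which is decidable by Tarski's theorem. So achievability of gain $\gamma$ is in $\Pi_1$.

**Termination of (2).** The iterates are computable rational polytopes, so termination is in $\Sigma_1$. If the machine rejects, the recursion terminates at $\emptyset$.

If the machine does not reject, we claim that
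$$
\{x:(x,\mathbf 1)\in X_\infty\}=\mathcal C.
$$
The inclusion $\subseteq$ follows by taking $w\equiv1$.

For $\supseteq$, let $x\in\mathcal C$ and modify the policy above. At time $0$, and for as long as the initial run of ones lasts, continue an admissible sequence that begins with $x$. While $\omega_2,\dots,\omega_{n+1}$ belong to this initial run, we have $\omega_1=1$, so (12) holds. All later runs, and the averaging step, are handled as before.

If the recursion terminated, $\mathcal C$ would thus be a rational polytope, contradicting Theorem 1. So the recursion terminates exactly when the machine rejects. ∎

## 5. Proof of Theorem 3

**The system.** The state stores the last $2n$ inputs and the last $n+1$ disturbances in two shift registers. It starts at the origin, so values at negative times are zero.

The polytope $Y_j'$ is the subset of $[-1,1]^{3n+1}$ defined by the following conditions, written for the state at time $r+n$:
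$$
(u_r,\dots,u_{r+n-1})\in X, \tag{13}
$$
$$
\|(u_r,\dots,u_{r+n-1})-x(j)\|\le2(1-w_{r-1})+2\sum_{s=r-n}^{r-1}u_s. \tag{14}
$$
The origin is an interior point because $\|x(j)\|=1<2$.

Call $r$ a *trigger* if
$$
w_{r-1}>\tfrac12\qquad\text{and}\qquad\sum_{s=r-n}^{r-1}u_s<\tfrac12.
$$
If all inputs lie in $[0,1]$, the left side of (14) is at most $1$. In that case (14) can fail only at a trigger. The input $u\equiv\frac12$ has no triggers, and it satisfies (13) by (10). So it is safe.

**The machine accepts.** Let $\sigma$ be the finitely supported admissible sequence of Section 3.2. It takes values in $[0,1]$, and $\sigma_0=1$. Set $u_t=\sigma_{t-r}$, where $r\le t$ is the latest trigger. Set $u_t=0$ if there has been no trigger. This policy is causal.

If $u_s>\frac12$, then none of $s+1,\dots,s+n$ is a trigger. The window beginning at $u_s$ is then a window of $\sigma$, and lies in $X$. Every other window lies in $X$ by (10). This proves (13).

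At a trigger $r$ we have $u_r=1$. The window beginning there is therefore $x(j)$, which proves (14).

Each trigger requires $w_{r-1}^2>\frac14$ and causes input energy at most $E=\sum_s\sigma_s^2$. Thus
$$
\sum_{t\le T}u_t^2\le4E\sum_{t\le T}w_t^2.
$$
So (3) holds with $\gamma^2=4E(2n+1)+n+1$.

**The machine does not accept.** We show that no safe policy satisfies (3), even if a constant $\beta$ is added to the right side. Suppose that one does. Its inputs $\bar u_t$ for $w\equiv0$ are square-summable, so $\bar u_t\to0$.

For each $r\ge1$, apply a unit impulse disturbance at time $r-1$. By causality, $u_t=\bar u_t$ for $t<r$. The sequence $\sigma^{(r)}=(u_r,u_{r+1},\dots)$ is admissible by (13), and its energy is at most $\gamma^2+\beta$. By (14), its first window tends to $x(j)$ as $r\to\infty$.

Pass to a pointwise convergent subsequence. The limit is an admissible square-summable sequence beginning with $x(j)$. This contradicts Theorem 1(b) or (c). ∎

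## 6. Further consequences and scope

**Other plants.** The undecidability in Theorem 1 holds for every rational controllable single-input pair $(A,B)$ of order 18, for example a chain of integrators.

Indeed, there are rational matrices $T$ and $J$ such that $T(A+BJ)T^{-1}$ is the shift and $TB$ is the last unit vector. Use the state constraint $\varepsilon T^{-1}X$. On admissible transitions, the input $u=Jx+(Tx^+)_n$ is $O(\varepsilon)$. So $|u|\le1$ is automatic for small rational $\varepsilon$, and the trajectories of the two systems correspond.

**The boundary of the decidable class.** The plant of Theorem 1 is in controllable canonical form, and its input bound is redundant. So the decidability theorem of [18] fails when rectangles are replaced by polytopes, even without disturbances.

**Markov decision processes.** The *initialized distributional safety* problem asks whether some strategy keeps the state distribution of a finite Markov decision process in a convex polytope, starting from a given distribution. It was known to be Skolem-hard; see [1].

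**Corollary 9.** Initialized distributional safety is undecidable for a fixed process with 36 states and a fixed closed polytope.

*Proof.* Take states $(i,\pm)$ for $1\le i\le n=18$. For $i\ge2$, the state $(i,\pm)$ moves to $(i-1,\pm)$. From $(1,\pm)$, two actions lead to $(n,+)$ and $(n,-)$ respectively.

Identify $x\in[-1,1]^n$ with the distribution giving mass $(1\pm x_i)/(2n)$ to $(i,\pm)$. Under any strategy, the distribution evolves by $x^+=(x_2,\dots,x_n,u)$ for some $u\in[-1,1]$. Each such $u$ is realized by choosing the first action with probability $(1+u)/2$. Now apply Theorem 1. ∎

**Scope.** The theorems concern exact constraint satisfaction over unbounded horizons. They are consistent with approximation schemes that relax or tighten the constraints [16], with the computability of each finite-horizon problem, and with designs that assume small disturbances and an invariant terminal set [9, 13]. They show that such methods cannot be completed to an exact general algorithm.

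The proofs use state constraints, so they do not settle reachability with convex input constraints alone [8]. Theorem 4 uses a given initial state, so it does not settle termination from all integer states.
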